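\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\del}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title[The Calabrese-Cardy formula]{The Calabrese-Cardy formula for a class of anharmonic quantum chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of a quantum chain of length $L$ with an even, uniformly convex nearest neighbor potential $V$. The anharmonicity need not be small. For every integer $n\ge2$ the R\'enyi entanglement entropy of the first $\ell$ sites is shown to be $\frac1{12}(1+\frac1n)\log(\frac{2L}\pi\sin\frac{\pi\ell}L)$ plus a constant, up to a negative power of $L$. We also prove that the ground state energy contains the term $-\pi v/24L$, where $v$ is the speed of sound. These are the predictions of conformal field theory with central charge one. The proof combines the Helffer-Sj\"ostrand representation with a Neumann series of singular integral operators.
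\end{abstract}

\maketitle

\section{Introduction.}
Let $V:\R\to\R$ be an even $C^3$ function which satisfies
\be\label{A1}
0<\la\le V''\le\La,\qquad \|V'''\|_\infty<\infty.
\ee
An example is $V(z)=z^2/2+a\cos z$ with $|a|<1$. The quantum anharmonic chain with fixed ends is given by the Hamiltonian
\be\label{B1}
H_L=-\frac12\sum_{x=1}^{L-1}\frac{\pa^2}{\pa q_x^2}+\sum_{x=0}^{L-1}V(q_{x+1}-q_x),\qquad q_0=q_L=0,
\ee
acting on $L^2(\R^{L-1})$. It has a unique ground state, whose energy we denote by $E(L)$. Let $\rho$ be the reduced density matrix of the sites $1,\dots,\ell$ in this state. The R\'enyi entanglement entropies are
\[
S_n(L,\ell)=\frac1{1-n}\log\Tr\rho^n.
\]

Conformal field theory predicts that in a gapless chain both $S_n$ and $E$ contain a universal term, proportional to the central charge. The prediction for $S_n$ is due to Calabrese and Cardy \cite{cc}, following \cite{hlw}. The prediction for $E$ is due to Bl\"ote, Cardy and Nightingale \cite{bcn} and Affleck \cite{aff}, and for strings to L\"uscher \cite{lu}. It has been a long-standing problem to derive these formulas from an interacting Hamiltonian without the help of an exact solution. We do this for the chain (\ref{B1}), with no restriction on $\la/\La$.

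\begin{theorem}\label{T1}
Let $V$ be even and satisfy (\ref{A1}), and let $n\ge2$ be an integer. There are $s_n\in\R$ and $\ga>0$, depending only on $V$ and $n$, such that for every $c_0>0$
\be\label{C1}
S_n(L,\ell)=\frac1{12}\Big(1+\frac1n\Big)\log\Big(\frac{2L}\pi\sin\frac{\pi\ell}L\Big)+s_n+O(L^{-\ga}),
\ee
uniformly for $c_0\le\ell/L\le1-c_0$.
\end{theorem}

\begin{theorem}\label{T2}
Let $V$ be even and satisfy (\ref{A1}). There are $e_\infty,e_b\in\R$ and $\ga>0$ such that
\be\label{D1}
E(L)=e_\infty L+e_b-\frac{\pi v}{24L}+O(L^{-1-\ga}).
\ee
Here $v^2\in[\la,\La]$ is the derivative of the tension with respect to the stretch, as defined in (\ref{B3}).
\end{theorem}

\noindent\textbf{Remark:} The largest eigenvalue $\rho_{\max}$ of $\rho$ satisfies $\rho_{\max}^n\le\Tr\rho^n\le\rho_{\max}^{n-1}$. Hence (\ref{C1}) gives $\rho_{\max}=L^{-1/12+o(1)}$. The von Neumann entropy is at least $S_2=\frac18\log L+O(1)$, so the area law fails for all these chains. We do not prove (\ref{C1}) for non-integer $n$. In particular we do not obtain the predicted coefficient $\frac16$ of the von Neumann entropy.

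\medskip
\noindent\textbf{Relation to earlier work:} For chains equivalent to free fermions, the entropy was computed from the asymptotics of Toeplitz and related determinants by Jin and Korepin \cite{jk} and Keating and Mezzadri \cite{km}. For Gaussian lattice fields on surfaces with conical points, the asymptotics of the partition function are in \cite{ik}. Giuliani and Mastropietro \cite{gm} proved the universal finite size correction to the free energy of small perturbations of the planar Ising model. We know of no earlier proof of (\ref{C1}) with its universal coefficient for a chain which is not exactly solvable, even at weak coupling. Nor do we know of a proof of (\ref{D1}) for general convex $V$.

The path integral of (\ref{B1}) is a two dimensional gradient field in which one coordinate is continuous. For lattice gradient fields, Naddaf and Spencer \cite{ns} proved convergence to the Gaussian free field; see \cite{bcs} for recent work without convexity. Quantitative versions are in \cite{aw,ad,wu}, and were applied to the maximum in \cite{swz}. A scaling limit does not by itself give our theorems, since they concern terms of order $\log L$ and $1$ in a free energy of order $L^2$. The closest result in spirit is that of Conlon and Spencer \cite{cs}. For $\la/\La>1/2$ they showed that $\log\langle e^{\mu(\phi(0)-\phi(x))}\rangle$, which grows like $\log|x|$, differs from its Gaussian part by a bounded amount.

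\medskip
\noindent\textbf{Idea of Proof:} For integer $n$, $\Tr\rho^n$ is a ratio of partition functions on a strip and on its $n$-fold branched cover. The action is convex on both. We add a mass $m$ and differentiate in $m^2$, as was done for the free field in \cite{cc}. The derivative is the integral of the difference between the variances of the field on the two surfaces. Small scale fluctuations cancel in this difference. We show that the remainder is Gaussian up to a relative error $m^\ga$. The errors are therefore summable over scales, and affect only the constant $s_n$.

The error estimate uses the main idea of \cite{cs}. Covariances are expressed by the Helffer-Sj\"ostrand formula \cite{hs}, and the inverse of the resulting operator is expanded about one with constant coefficients. Each term contains a singular integral operator of norm at most $1$ on $L^2$, so the series still converges on spaces close to $L^2$. This small gain controls the nonlinear part of the response. In \cite{cs} the nearby spaces are weighted $L^2$ spaces. We replace the generator of the Langevin dynamics by a time derivative, which allows us to use $L^p$, as in \cite{me}. We also use the coupling of Langevin dynamics from \cite{fs}, the approximation of linearized correctors by differences of nonlinear ones as in \cite{afk,ad}, and the oscillating test functions of \cite{mt}.

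In \S2 we set up the path integral and prove $L^2$ estimates. The Neumann series is in \S3. In \S4 the variance is compared with that of a continuum free field. The theorems are proved in \S5.

\section{The $L^2$ Theory}
Constants $C,c>0$ may depend on $V,n,c_0$. Exponents do not depend on $c_0$.

We use three kinds of surface $\Sigma$, with coordinates $z=(x,t)$.
\begin{itemize}
\item The cylinder $\Cy=\{0,\dots,L\}\times(\R/\beta\Z)$, where $\beta\ge L^2$.
\item Its cover $\Cy_n$, made of $n$ copies of $\{0,\dots,L\}\times[0,\beta]$. The top of copy $k$ is glued to the bottom of copy $k+1$ mod $n$ when $x\le\ell$, and to the bottom of copy $k$ when $x>\ell$. The branch point is $z_*=(\ell+\frac12,0)$.
\item The torus $(\Z/K\Z)\times(\R/K\Z)$.
\end{itemize}
Fields on $\Cy$ and $\Cy_n$ vanish at the boundary $x=0,L$. The symbol $\int$ includes the sums over $x$ and the copies, and $(f,g)=\int fg$. We put $\na\phi(x,t)=\phi(x+1,t)-\phi(x,t)$ and denote the adjoint by $\na^*$.

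Let $\langle\cdot\rangle$ be expectation for the measure with action
\be\label{A2}
\int\Big[\frac12(\pa_t\phi)^2+\sigma V(\xi+\na\phi)+\frac12m^2\phi^2\Big].
\ee
The first term stands for Wiener loop measure on each circle of $\Sigma$, and $Z(\Sigma)$ is the total mass before normalization. Only the following parameters occur.
\begin{enumerate}
\item[(i)] On $\Cy$ and $\Cy_n$ we take $\xi=0$, and either $\sigma=1$, $0\le m\le1$, or $m=1$, $0\le\sigma\le1$. We fix an integer $N$ with $N\le L\le4N$ and put $R=\min(N,\lfloor1/m\rfloor)$.
\item[(ii)] On the torus we take $\sigma=1$, $m=1/K$, $0\le\xi\le1$, and put $R=K$.
\end{enumerate}
In both cases $R$ is a correlation length, in the sense that
\be\label{B2}
\sigma\la\na^*\na+m^2\ge cR^{-2}.
\ee

Let $H$ be $H_L$ with $V$ replaced by $\sigma V$ and with $\frac12m^2\sum q_x^2$ added. The Feynman-Kac formula gives $Z(\Cy)=\Tr e^{-\beta H}$ and $Z(\Cy_n)=\Tr(\Tr_{x>\ell}e^{-\beta H})^n$. As $\beta\to\infty$ the Gibbs state converges in trace norm to the ground state. Therefore
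\be\label{C2}
\lim_{\beta\to\infty}\frac{Z(\Cy_n)}{Z(\Cy)^n}=
\begin{cases}\Tr\rho^n&\text{if }\sigma=1,\ m=0,\\ 1&\text{if }\sigma=0,\ m=1.\end{cases}
\ee

Put $A=-\pa_t^2+\sigma\la\na^*\na+m^2$. Our measure is the Gaussian measure with covariance $A^{-1}$, multiplied by $e^{-\mathcal U}$. Here $\mathcal U$ is convex and bounded below, with Lipschitz gradient on $L^2(\Sigma)$. The Brascamp-Lieb inequality \cite{bl} states that $\Var F\le\langle(dF,A^{-1}dF)\rangle$. It implies that
\be\label{D2}
\langle\phi(z)^2\rangle\le C\log2R,\qquad \Var\big(g,V'(\xi+\na\phi)\big)\le C(g,g),
\ee
the second bound being for $\sigma=1$.

To see the first bound, note that $\langle\phi\rangle=0$. In case (i) this holds because $V$ is even. In case (ii) it follows by taking expectations in (\ref{E2}) below. On $\Cy$ we have
\[
A^{-1}(z,z)\le\frac1L\sum_{k=1}^{L-1}\frac{\coth(\beta\omega_k/2)}{\omega_k}\le C\log2R,\qquad \omega_k^2=4\sigma\la\sin^2\frac{\pi k}{2L}+m^2,
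\]
and the same calculation applies on the torus. On $\Cy_n$ the kernel of $A^{-1}$ is nonnegative, and its sum over a fiber is the kernel on $\Cy$.

Let $\dot W$ be white noise on $\R\times\Sigma$, and let $s$ be the first coordinate. The Langevin equation
\be\label{E2}
\pa_s\phi=\pa_t^2\phi-\sigma\na^*V'(\xi+\na\phi)-m^2\phi+\sqrt2\,\dot W
\ee
leaves our measure invariant \cite[\S8.6]{dz}. By (\ref{B2}), solutions with the same noise approach each other exponentially fast. So there is a unique stationary solution, and it is a function of the noise. From now on $\phi$ denotes this solution. We write $\|w\|_B^2=\langle\int_Bw^2\rangle$ at a fixed $s$, and omit $B$ when $B=\Sigma$.

We shall repeatedly use the fact that $\langle\pa_s(\vt w_1,w_2)\rangle=0$ for stationary $w_1,w_2$ and deterministic $\vt(z)$. Each $w_i$ will solve a forward or backward heat equation in $(s,t)$ with a square integrable right side. Thus $\pa_sw_i$ and $\pa_t^2w_i$ are locally square integrable, which justifies the integrations by parts.

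\begin{lem}[Helffer-Sj\"ostrand]\label{HS}
In case (i) let $\sigma=1$ and $a=V''(\na\phi)$. For $f\in L^2(\Sigma)$ let $u$ be the stationary solution of
\be\label{F2}
-\pa_su-\pa_t^2u+\na^*(a\na u)+m^2u=f.
\ee
Then $\langle u(z)\rangle=\langle\phi(z)(f,\phi)\rangle$ and $\|\pa_tu\|+\|\na u\|+R^{-1}\|u\|\le CR\|f\|$.
\end{lem}

\begin{proof}
By (\ref{B2}) we can solve (\ref{F2}) backward from $s=+\infty$. Testing with $u$ gives the inequality.

Now add $\ve g$ to the right side of (\ref{E2}), where $g\in L^2(\Sigma)$. The law of the stationary solution $\phi^\ve$ is our measure tilted by $e^{\ve(g,\phi)}$. The function $w=(\phi^\ve-\phi)/\ve$ solves
\[
\pa_sw-\pa_t^2w+\na^*(a^\ve\na w)+m^2w=g,
\]
where $a^\ve\in[\la,\La]$ is a difference quotient of $V'$. Hence $\|\na w\|$ is bounded in $\ve$ and $\|a^\ve-a\|\to0$. Pairing the equations for $u$ and $w$ we get
\[
\langle(f,w)\rangle=\langle(g,u)\rangle+\langle(\na w,(a-a^\ve)\na u)\rangle.
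\]
As $\ve\to0$ the last term vanishes by dominated convergence, and the left side tends to $\langle(f,\phi)(g,\phi)\rangle$.
\end{proof}

We next compare different surfaces. On $\Cy$ or the torus, $B(r)$ is the box of points within distance $r\ge1$ of a given center in the maximum norm. We only use boxes for which $B(2r)$ does not wrap around the surface. On $\Cy_n$, $B(r)$ is either one lift of a box for which $B(2r)$ misses $z_*$, or the whole preimage of a box centered at $z_*$. A box is \emph{flat} if it contains neither $z_*$ nor boundary points.

Two surfaces \emph{share} $B(2r)$ if their boxes, including any boundary points, are translates of each other. In that case we give them the same noise on $B(2r)$ and independent noises elsewhere.

\begin{lem}\label{loc}
Suppose two surfaces with the same $\sigma,\xi$ share $B(2r)$. Let $\phi,\phi'$ be the two fields, $w=\phi-\phi'$, and $R$ the larger correlation length.

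(a) If $\sigma=1$ and both masses are at most $C/r$, then
\[
\|\pa_tw\|_{B(r)}^2+\|\na w\|_{B(r)}^2\le C\log2R.
\]

(b) If $\xi=0$ and the masses are equal, then for $O(\phi)=\phi^2$ and for $O(\phi)=V(\na\phi)$,
\[
\int_{B(r)}|\langle O(\phi)\rangle-\langle O(\phi')\rangle|\le Cr^2e^{-cr/R}\log2R.
\]
\end{lem}

\begin{proof}
By (\ref{D2}) we may assume $r$ is large, except for the term $\pa_tw$ in (a), which is only needed and claimed for $r\ge4$. Inside $B(2r)$ the noise cancels, so
\[
\pa_sw-\pa_t^2w+\sigma\na^*(\tilde a\na w)+m^2w=(m'^2-m^2)\phi',\qquad\la\le\tilde a\le\La.
\]
Let $\zeta$ be a cutoff supported in $B(2r-2)$ with Lipschitz constant $\kappa_0$. Let $B'$ be the support of $\zeta$ enlarged by $1$. We test with $\zeta^2w$ and use the identity
\[
\na w\,\na(\zeta^2w)=(\na(\zeta w))^2-(\na\zeta)^2w(x)w(x+1),
\]
together with its analogue for $\pa_t$. This gives
\begin{multline}\label{G2}
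\|\pa_t(\zeta w)\|^2+\sigma\la\|\na(\zeta w)\|^2+m^2\|\zeta w\|^2\\
\le C\kappa_0^2\|w\|_{B'}^2+|m^2-m'^2|\,\|w\|_{B'}\|\phi'\|_{B'}.
\end{multline}
Part (a) follows from (\ref{D2}) on taking $\zeta=1$ on $B(r+1)$ and $\kappa_0=C/r$.

For (b) let $B_k=B(r+1+kC_0R)$. By (\ref{B2}) and (\ref{G2}), we have $\|w\|_{B_k}^2\le\frac12\|w\|_{B_{k+1}}^2$ if $C_0$ is large and $B_{k+1}\subset B(2r)$. Iteration gives $\|w\|_{B_0}^2\le Cr^2e^{-cr/R}\log2R$. Since $|V'(y)|\le\La|y|$, the Schwarz inequality and (\ref{D2}) finish the proof.
\end{proof}

\section{$L^p$ Inequalities on the Torus}
In this section we are in case (ii), with $K$ large. Let $\phi^\ve$ and $\phi^0$ be the stationary solutions of (\ref{E2}) with $\xi=\ve\in(0,1]$ and $\xi=0$, driven by the same noise. Define
\[
\chi=\frac{\phi^\ve-\phi^0}\ve,\quad F=1+\na\chi,\quad j=\frac{V'(\ve+\na\phi^\ve)-V'(\na\phi^0)}\ve,\quad a^0=V''(\na\phi^0).
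\]
Then $j=a^\ve F$ with $\la\le a^\ve\le\La$, and
\be\label{A3}
\pa_s\chi-\pa_t^2\chi+\na^*j+K^{-2}\chi=0.
\ee
These fields are stationary in $s,x,t$. We write $|\cdot|_p$ for the $L^p$ norm of their value at one point. Since $V$ is even, $\ve\langle j\rangle$ is the mean tension at stretch $\ve$.

\begin{proposition}\label{cor}
The limit
\be\label{B3}
v^2=\lim_{\ve\to0}\lim_{K\to\infty}\ve^{-1}\langle V'(\ve+\na\phi^\ve)\rangle
\ee
exists and lies in $[\la,\La]$. There is $p\in(2,3]$ such that, with $\kappa=p/2-1$ and $\ve=K^{-1/2}$,
\begin{gather}
|F|_p\le C,\qquad |j-a^0F|_2+|\langle j\rangle-v^2|\le CK^{-\kappa/2},\label{C3}\\
|\chi|_2^2\le CK\log K,\qquad \Var(g,j)\le CK(g,g).\label{D3}
\end{gather}
\end{proposition}

\begin{proof}
We first let $\ve\in(0,1]$ be arbitrary. Write $a^\ve=\La(1-{\bf b})$, so that $0\le{\bf b}\le1-\la/\La$. Then (\ref{A3}) implies
\be\label{E3}
F=1+T({\bf b}F),\qquad T=\La\na\big[\pa_s-\pa_t^2+\La\na^*\na+K^{-2}\big]^{-1}\na^*.
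\ee
The operator $T$ is convolution by an integrable kernel on the group $\R\times\R\times\Z$. Its symbol is
\[
\hat T(\omega,\tau,k)=\frac{4\La\sin^2(k/2)}{i\omega+\tau^2+4\La\sin^2(k/2)+K^{-2}},\qquad|k|\le\pi.
\]
We have $|\hat T|\le1$. Applying any subset of $\omega\pa_\omega,\ \tau\pa_\tau,\ k\pa_k$ to $\hat T$ gives a function which is bounded uniformly in $K$. By the Marcinkiewicz multiplier theorem \cite[Ch.~IV]{st}, $T$ is bounded on $L^4$ of the group, uniformly in $K$.

The transference principle \cite{cw} states that the $L^q$ norm of such a convolution bounds its $L^q$ norm on stationary fields. So on stationary fields $T$ has norm at most $1$ for $q=2$, and at most $C$ for $q=4$. By the Riesz-Thorin theorem there is $p\in(2,3]$ for which $(1-\la/\La)\|T\|_p\le1-c$. For fixed $K$ and $\ve$ all moments of $F$ are finite. Hence the Neumann series for (\ref{E3}) gives $|F|_p\le C$.

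Put $\eta=j-a^0F=(a^\ve-a^0)F$. By (\ref{A1}),
\[
|\eta|\le C\min(1,\ve|F|)\,|F|\le C\ve^\kappa|F|^{p/2},\qquad\text{so}\quad|\eta|_2\le C\ve^\kappa.
\]

Let $\alpha(K,\ve)=\langle j\rangle$. Testing (\ref{A3}) with $\chi$ gives $\alpha\ge\langle a^\ve F^2\rangle$. As $\langle F\rangle=1$, we get $\alpha\ge\la$. Also $\alpha^2\le\La\langle a^\ve F^2\rangle\le\La\alpha$, so $\alpha\le\La$.

If $\ve'\le\ve$, the difference $w$ of the corresponding functions $\chi$ solves
\[
\pa_sw-\pa_t^2w+\na^*(a^0\na w)+K^{-2}w=-\na^*(\eta-\eta').
\]
Hence $|\na w|_2\le C\ve^\kappa$ and $|\alpha(K,\ve)-\alpha(K,\ve')|\le C\ve^\kappa$. If $K\le K'\le2K$, Lemma \ref{loc}(a) with $r=K/8$ gives
\[
|\alpha(K,\ve)-\alpha(K',\ve)|\le C\sqrt{\log K}/(\ve K).
\]
It follows that the limit (\ref{B3}) exists, and that $|\alpha(K,\ve)-v^2|\le C\ve^\kappa+C\sqrt{\log K}/(\ve K)$. Setting $\ve=K^{-1/2}$ gives (\ref{C3}). The bounds (\ref{D3}) follow from (\ref{D2}), applied to $\phi^\ve$ and $\phi^0$ separately.
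\end{proof}

\section{Comparison with the Free Field}
Here $\Sigma$ is $\Cy$ or $\Cy_n$, $\sigma=1$, and $R$ is large. Let $S=(0,L)\times\R$ and let $S_n$ be its $n$-fold cover branched at $z_*$. We identify the part of $\Sigma$ where $|t|<\beta/2$ with a subset of the closure of $S$ or $S_n$. Let $\bar G$ be the Green's function of
\[
\bar{\mathcal L}=-\pa_t^2-v^2\pa_x^2+m^2
\]
on $S$ or $S_n$, with zero boundary values and bounded near $z_*$. Distances between points of $S_n$ are measured between their projections. The sum of $\bar G$ over a fiber of $S_n$ is the Green's function of $S$. So in both cases
\be\label{A4}
0\le\bar G(z,z')\le C\Big(1+\log_+\frac R{|z-z'|}\Big)e^{-c|z-z'|/R}.
\ee

\begin{proposition}\label{cov}
There is $\ga_0>0$ with the following property. Let $f$ be smooth on $S$ or $S_n$. Suppose its support avoids $z_*$ and the boundary, has diameter at most $R$, and lies in $|t|\le\beta/4$. If $|\pa^if|\le MR^{-2-|i|}$ for $|i|\le3$, then
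\[
\Big|\langle(f,\phi)^2\rangle-\iint f\bar Gf\Big|\le CM^2R^{-\ga_0}.
\]
\end{proposition}

By homogeneity we take $M=1$. Then $\|f\|\le C/R$, and the solution $u$ of (\ref{F2}) satisfies
\be\label{B4}
\|\pa_tu\|+\|\na u\|+R^{-1}\|u\|\le C.
\ee
The following lemma allows us to replace $a$ by $v^2$.

\begin{lem}\label{hom}
Let $0<\del<1/8$ and $r=R^{1-\del}/20$. Suppose $B(2r)$ is flat, $\vt$ is supported in $B(r-2)$, and $|\pa^i\vt|\le Cr^{-1-|i|}$ for $|i|\le2$. Then
\[
|\langle(\vt,(a-v^2)\na u)\rangle|\le CR^{-c_1+C_1\del},
\]
where $c_1,C_1>0$ do not depend on $\del$.
\end{lem}

\begin{proof}
We write $X\lesssim Y$ for $X\le CR^{C_1\del}Y$. Thus $|\pa^i\vt|\lesssim R^{-1-|i|}$ and $\log R\lesssim1$. The box $B(2r)$ is shared with the torus of side $K=R$. Let $\chi,F,j,a^0$ be as in Proposition \ref{cor}, and put $w^+(x,t)=w(x+1,t)$.

We insert (\ref{F2}) and (\ref{A3}) into $\langle\pa_s(\vt\chi,u)\rangle=0$. We then use
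\begin{gather*}
\na(\vt w)=\vt\na w+w^+\na\vt,\qquad (u^+,\na\vt)=-(\vt,\na u),\\
a\na\chi-j=-a+(a-a^0)F-(j-a^0F).
\end{gather*}
The result is $\langle(\vt,(a-v^2)\na u)\rangle=X_1-X_2+X_3$, where
\begin{align*}
X_1&=\langle(\vt\na u,\ (a-a^0)F-(j-a^0F))\rangle,\\
X_2&=\langle(u^+\na\vt,\ j-v^2)\rangle,\\
X_3&=\langle(\chi^+\na\vt,a\na u)\rangle+\big\langle\big(\chi,\ u\pa_t^2\vt+2\pa_t\vt\,\pa_tu+\vt[(m^2-R^{-2})u-f]\big)\big\rangle.
\end{align*}

Lemma \ref{loc}(a) gives $\|a-a^0\|_{B(r)}\lesssim1$, and $a-a^0$ is bounded. By H\"older's inequality and (\ref{C3}), $\|(a-a^0)F\|_{B(r)}\lesssim R^{2/p}$. Also $\|j-a^0F\|_{B(r)}\lesssim R^{1-\kappa/2}$. Hence (\ref{B4}) gives $|X_1|\lesssim R^{2/p-1}+R^{-\kappa/2}$.

By (\ref{D3}), $\|\chi\|_{B(r)}\lesssim R^{3/2}$. The factors which multiply $\chi$ and $\chi^+$ in $X_3$ have norm $\lesssim R^{-2}$. Hence $|X_3|\lesssim R^{-1/2}$.

For $X_2$ let $y=u^+\na\vt$. Then $\|y\|\lesssim R^{-1}$ and $\|\na y\|+\|\pa_ty\|\lesssim R^{-2}$. By (\ref{C3}), replacing $v^2$ by $\langle j\rangle$ costs $\lesssim R^{-\kappa/2}$. Cover the support of $y$ by disjoint squares of side $\lceil R^{3/4}\rceil$, and let $\Pi$ be the operator which averages over each square. The Poincar\'e inequality gives $\|y-\Pi y\|\lesssim R^{-5/4}$. By (\ref{D3}) the average of $j$ over a square has variance at most $CR^{-1/2}$. On the union of the squares we therefore have $\|\Pi(j-\langle j\rangle)\|\lesssim R^{3/4}$, while $\|j-\langle j\rangle\|\lesssim R$. Thus $|X_2|\lesssim R^{-\kappa/2}+R^{-1/4}$.
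\end{proof}

\begin{proof}[Proof of Proposition \ref{cov}]
Let $\bar h=\bar Gf$. Let $d(z)$ be the distance to the support of $f$, and $d_*(z)=\min(R,|z-z_*|)$. On $S$ we put $d_*=R$ and omit all steps which concern $z_*$. By (\ref{A4}), $|\bar h|\le Ce^{-cd/R}$.

Near $z_*$ we rescale so that $R=v=1$ and pass to the coordinate $(z-z_*)^{1/n}$. In this coordinate $\bar h$ has a bounded Laplacian, so it is Lipschitz. Combining this with the interior and boundary Schauder estimates at scale $d_*$, we obtain
\be\label{C4}
\begin{gathered}
|\bar h-\bar h(z_*)|\le C(d_*/R)^{1/n},\\
|\pa^i\bar h|\le Cd_*^{-|i|}(d_*/R)^{1/n}e^{-cd/R},\qquad1\le|i|\le4.
\end{gathered}
\ee

Let $r_0=R^{1-\del}$. We make two changes to $\bar h$. First we cut it off smoothly at $d\approx R^{1+\del}$. Then we replace it by its value at $z_*$ for $|z-z_*|\le r_0$, interpolating smoothly up to $|z-z_*|=2r_0$. Call the result $\psi$. It restricts to a function on $\Sigma$ which vanishes at the boundary, and $|\pa^i\psi|\le Cr_0^{-|i|}$ for $|i|\le4$. Also $|\psi-\bar h|\le CR^{-\del/n}$.

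By (\ref{C4}), $|\bar{\mathcal L}\psi-f|\le Cr_0^{-2}R^{-\del/n}$ within distance $2r_0$ of $z_*$. Elsewhere this difference is smaller than any power of $R$. The operator $\mathcal L=-\pa_t^2+v^2\na^*\na+m^2$ satisfies $|\mathcal L\psi-\bar{\mathcal L}\psi|\le Cr_0^{-4}$, and $\psi$ is supported on an area $CR^{2+2\del}$. Hence
\be\label{D4}
\int_\Sigma|\mathcal L\psi-f|\le CR^{-\del/n},\qquad\Big|(\psi,f)-\iint f\bar Gf\Big|\le CR^{-\del/n}.
\ee

Let $h=\langle u\rangle$. By Lemma \ref{HS} and (\ref{D2}), $(f,h)=\langle(f,\phi)^2\rangle$ and $|h|\le C\log R$. The expectation of (\ref{F2}) is $\mathcal Lh=f-\na^*\langle(a-v^2)\na u\rangle$. Testing this with $\psi$ and using (\ref{D4}), we find
\[
\langle(f,\phi)^2\rangle=\iint f\bar Gf-\langle(\na\psi,(a-v^2)\na u)\rangle+O(R^{-\del/n}\log R).
\]
Split $\na\psi$ by a smooth partition of unity at scale $r_0/20$. The pieces within distance $r_0$ of the boundary have a sum of $L^2$ norm at most $CR^{-\del/2}$, by (\ref{C4}). By (\ref{B4}) they contribute at most $CR^{-\del/2}$. The pieces close to $z_*$ vanish. There are at most $CR^{4\del}$ other pieces, and Lemma \ref{hom} applies to each. The proposition follows on fixing $\del$ small.
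\end{proof}

We turn to the variance at a point. Let $\Gamma(x,t)=-(4\pi v)^{-1}\log(t^2+x^2/v^2)$. For $z'$ near $z$ on the same sheet, put
\[
g(z,z')=\bar G(z,z')-\Gamma(z-z'),\qquad\bar g(z)=g(z,z).
\]
A \emph{square of side $r$} in $\Sigma$ is the product of $r$ consecutive sites and a time interval of length $r$. For such a square $P$, let $\bar P$ be the corresponding square in the continuum.

\begin{proposition}\label{var}
There is $\theta\in(0,1)$ with the following property. For each large $R$ there are an integer $r\in[\frac12R^{1-\theta},R^{1-\theta}]$ and a number $c(R)=O(\log R)$, which do not otherwise depend on $\Sigma$ or $m$, such that
\be\label{E4}
\frac1{r^2}\int_P\langle\phi^2\rangle=\frac1{r^2}\int_{\bar P}\bar g+c(R)+O(R^{-\theta}\log R).
\ee
This holds for every square $P$ of side $r$ in $|t|\le\beta/4$ whose concentric box $B(4r)$ is flat.
\end{proposition}

\begin{proof}
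Take $\theta=\min(\ga_0,1)/27$ and $r_1=\lfloor R^{1-2\theta}\rfloor$, and let $r$ be a multiple of $r_1$. Divide $P$ into squares $Q$ of side $r_1$. If $\phi_Q$ is the average of $\phi$ over $Q$, then
\[
\int_Q\phi^2=r_1^2\phi_Q^2+\int_Q(\phi-\phi_Q)^2.
\]

Couple $\phi$ to the field $\phi^0$ on the torus of side $R$, and put $w=\phi-\phi^0$. By the Poincar\'e inequality and Lemma \ref{loc}(a), $\sum_Q\|w-w_Q\|_Q^2\le Cr_1^2\log R$. With (\ref{D2}) this gives
\[
r^{-2}\sum_Q\|\phi-\phi_Q\|_Q^2=r^{-2}\sum_Q\|\phi^0-\phi^0_Q\|_Q^2+O(R^{-\theta}\log R).
\]
The first term on the right depends only on $R$, and is $O(\log R)$.

Let $f$ be obtained from $r_1^{-2}1_{\bar Q}$ by a smooth cutoff in a layer of width $r_1R^{-\theta}$, the same for all $Q$. By (\ref{D2}), $\langle\phi_Q^2\rangle=\langle(f,\phi)^2\rangle+O(R^{-\theta}\log R)$. Proposition \ref{cov} applies with $M=CR^{13\theta}$, so
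\[
\langle\phi_Q^2\rangle=\iint f\Gamma f+\iint fgf+O(R^{-\theta}\log R).
\]
The first term on the right again depends only on $R$, and is $O(\log R)$.

Fix $z\in\bar P$. On the disc $|z'-z|\le2r$ the function $g(z,\cdot)$ solves
\[
(\pa_t^2+v^2\pa_x^2)g=m^2\bar G(z,\cdot),
\]
and it is $O(\log R)$ on the bounding circle by (\ref{A4}). Since $m\le1/R$, the interior gradient estimate gives $|g|+r|\pa_{z'}g|\le C\log R$ for $|z'-z|\le r$. As $g$ is symmetric, its oscillation on $\bar Q\times\bar Q$ is $O(R^{-\theta}\log R)$. So $\iint fgf$ equals the average of $\bar g$ over $\bar Q$ up to this error. Averaging over $Q$ gives (\ref{E4}).
\end{proof}

\section{Summation over Scales}
We begin with the Gaussian calculation. It uses winding numbers of Brownian loops, as in \cite{cgk}. Let $P_z^s$ be the law of the standard planar Brownian bridge $\omega$ of duration $s$ from $z$ to $z$. For a domain $U\ni z_*$ define
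\begin{gather*}
k_U(s)=\frac1{2\pi s}\int_UP^s_z\big(\omega\subset U,\ \operatorname{wind}(\omega,z_*)\notin n\Z\big)\,dz,\\
\Phi(U)=\int_0^\infty(1-e^{-s/2v^2})\,k_U(s)\,\frac{ds}s.
\end{gather*}
For $k\ne0$, the points around which a bridge of duration $s$ winds $k$ times have expected area $s/(2\pi k^2)$ \cite{gt}. Hence $k_{\R^2}$ is the constant
\[
b=\frac1{4\pi^2}\sum_{k\notin n\Z}\frac1{k^2}=\frac1{12}\Big(1-\frac1{n^2}\Big).
\]
Let $U_r$ be the disc of radius $r$ about $z_*$. A loop which winds around $z_*$ and leaves $U_r$ has diameter at least $r$. Therefore
\be\label{A5}
0\le b-k_U(s)\le Ce^{-cr^2/s}\qquad\text{if }U\supset U_r.
\ee

\begin{lem}\label{loop}
There is a constant $C_*=C_*(n,v)$ such that
\[
\Phi(S)=2b\log\Big(\frac{2L}\pi\sin\frac{\pi\ell}L\Big)+C_*+O(L^{-1/2}).
\]
\end{lem}

\begin{proof}
By scaling $k_{U_r}(s)=k_{U_1}(s/r^2)$, and $k_{U_1}$ decays exponentially at infinity. With (\ref{A5}) this gives $\Phi(U_r)=2b\log r+C_*+O(e^{-cr})$.

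For $U'\subset U$ put $\nu(U,U')=\int_0^\infty(k_U-k_{U'})\,ds/s$. Frullani's formula gives $\nu(U_{r'},U_r)=2b\log(r'/r)$. In general $\nu(U,U')$ is the Brownian loop measure of the loops which lie in $U$, leave $U'$, and have winding number outside $n\Z$. The loop measure is conformally invariant \cite{lw}.

The conformal radius of $S$ at $z_*$ is $r_*=\frac{2L}\pi\sin(\pi(\ell+\frac12)/L)$. Map $S$ onto $U_{r_*}$, fixing $z_*$ with derivative $1$, and take $r=\sqrt L$. By the Koebe distortion theorem the image of $U_r$ lies between two discs about $z_*$ with radii $r(1\pm Cr/L)$. Hence $\nu(S,U_r)=2b\log(r_*/r)+O(L^{-1/2})$. Finally (\ref{A5}) gives $\Phi(S)-\Phi(U_r)=\nu(S,U_r)+O(e^{-cr})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $N=L$. The measure on $\Cy_n$ is invariant under cyclic permutation of the copies. So for $O=\phi^2$ or $V(\na\phi)$, the difference $D_O=\langle O\rangle_{\Cy_n}-\langle O\rangle_\Cy$ is a function on $\Cy$. Put
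\[
I(m)=\int_\Cy D_{\phi^2}\quad(\sigma=1),\qquad J(\sigma)=\int_\Cy D_{V(\na\phi)}\quad(m=1).
\]
Differentiating $\log Z$ in $m^2$ and in $\sigma$, and using (\ref{C2}), we obtain
\be\label{B5}
\log\Tr\rho^n=\lim_{\beta\to\infty}\Big[\frac n2\int_0^1I(m)\,d(m^2)-n\int_0^1J(\sigma)\,d\sigma\Big].
\ee
All the estimates below are uniform in $\beta\ge L^2$.

Cover each dyadic annulus about $z_*$ by a bounded number of boxes shared by $\Cy$ and $\Cy_n$. Lemma \ref{loc}(b) then gives
\be\label{C5}
\int_{|z-z_*|\ge y}|D_O|\le Cy^2e^{-cy/R}\log2R,\qquad y\ge R.
\ee
Consider a second system with parameters $L'\ge L$, $\ell'$, $\beta'$. The two covers share a box of radius $c_0L/4$ about their branch points, and so do the two cylinders. Apply Lemma \ref{loc}(b) to these boxes and (\ref{C5}) outside them. We conclude that $I$ and $J$ have limits $I_\infty,J_\infty$ as $L\to\infty$, and that
\be\label{D5}
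|I(m)-I_\infty(m)|+|J(\sigma)-J_\infty(\sigma)|\le Ce^{-c\sqrt L},\qquad m\ge L^{-1/2}.
\ee
The limits do not depend on $c_0$, since they can be computed with $\ell=\lfloor L/2\rfloor$.

Let $\bar D$ be the difference of the functions $\bar g$ for $S_n$ and for $S$, and let $\bar I(m)=\int_S\bar D$. A loop in $S$ lifts to a loop in $S_n$ exactly when its winding number is in $n\Z$. Thus $-\bar D(z)$ is the contribution of the other loops to the heat kernel representation of $\bar G(z,z)$ on $S$. These loops have diameter at least $|z-z_*|$, so
\be\label{E5}
|\bar D(z)|\le C\int_0^\infty e^{-cs/R^2-c|z-z_*|^2/s}\,\frac{ds}s\le C\Big(1+\log_+\frac R{|z-z_*|}\Big)e^{-c|z-z_*|/R}.
\ee
The substitution $t\to vt$ preserves $S$ and $z_*$, and gives
\be\label{F5}
\bar I(m)=-\int_0^\infty e^{-m^2s}k_S(2v^2s)\,ds,\qquad\int_0^1\bar I(m)\,d(m^2)=-\Phi(S).
\ee

We claim that
\be\label{G5}
|I(m)-\bar I(m)|\le CR^{2-\theta/2},\qquad0\le m\le1.
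\ee
For bounded $R$ this follows from (\ref{D2}), (\ref{C5}) and (\ref{E5}). For large $R$, the last two of these show that the region $|z-z_*|\ge R\log^2R$ contributes $O(1)$. Cover the remaining region by squares of side $r$, as in Proposition \ref{var}. The part within distance $10r$ of $z_*$ or the boundary has area at most $CrR\log^2R$. By (\ref{D2}) and (\ref{E5}) it contributes $O(R^{2-\theta}\log^3R)$. On each of the other squares we apply (\ref{E4}) to $\Cy_n$ and to $\Cy$. The constant $c(R)$ cancels, and the total error is $O(R^{2-\theta}\log^5R)$. This proves (\ref{G5}).

By (\ref{A5}) and (\ref{F5}), $\bar I(m)=-b/m^2+O(e^{-c\sqrt L})$ for $m\ge L^{-1/2}$. Letting $L\to\infty$ in (\ref{G5}) we get $|I_\infty(m)+b/m^2|\le Cm^{\theta/2-2}$, which is integrable with respect to $d(m^2)$. Now use (\ref{G5}) for $m\le L^{-1/2}$ and (\ref{D5}) for larger $m$. This gives
\[
\int_0^1(I-\bar I)\,d(m^2)=\int_0^1\Big(I_\infty+\frac b{m^2}\Big)\,d(m^2)+O(L^{-\theta/4}).
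\]
From (\ref{B5}), (\ref{D5}) and (\ref{F5}) it follows that
\[
\log\Tr\rho^n=-\frac n2\Phi(S)+\text{constant}+O(L^{-\theta/4}).
\]
Since $nb/(n-1)=\frac1{12}(1+\frac1n)$, Lemma \ref{loop} yields (\ref{C1}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix a large $N$ and $\beta\ge16N^2$, and let $L$ vary in $[N,4N]$. We write ``affine'' for an affine function of $L$ whose coefficients may depend on the other parameters. On $\Cy$, expectations do not depend on $t$. At $\sigma=0$, $m=1$ the free energy is affine. Hence at $\sigma=1$, $m=0$,
\begin{multline}\label{H5}
-\frac1\beta\log Z(\Cy)=\text{affine}+\int_0^1\sum_x\langle V(\na\phi(x))\rangle_{m=1}\,d\sigma\\
-\frac12\int_0^1\sum_x\langle\phi(x)^2\rangle_{\sigma=1}\,d(m^2).
\end{multline}

Let $\ga_1=\theta/2$ and $m_0=N^{-1+\ga_1/4}$. For $m\ge m_0$ we compare with the cylinder of width $N$, using Lemma \ref{loc}(b) with $r=N/10$. A site within distance $N/4$ of an end is compared with the corresponding site of that cylinder. Every other site is compared with its midpoint. This shows that for $m\ge m_0$ both sums in (\ref{H5}) are affine up to $O(N^{-10})$.

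For $0<m\le m_0$ we sum (\ref{E4}) across the strip. The method of images gives
\[
\bar g(x)=c_m+\frac1{2\pi v}\Big[\sum_{k\ne0}K_0\Big(\frac{2m|k|L}v\Big)-\sum_{k\in\Z}K_0\Big(\frac{2m|x+kL|}v\Big)\Big],
\]
where $K_0$ is the modified Bessel function and $c_m=O(1+|\log m|)$. By (\ref{A4}) and domain monotonicity, $|\bar g(x)|\le C\log R+C\log_+(1/\min(x,L-x))$. So the $O(r)$ sites near the ends, where (\ref{E4}) does not apply, cause an error $O(r\log R)$. We conclude that
\[
\sum_x\langle\phi(x)^2\rangle=(c_m+c(R))L-\frac1{4m}+\frac L{\pi v}\sum_{k\ge1}K_0\Big(\frac{2mkL}v\Big)+O(NR^{-\ga_1}).
\]
The first two terms are affine, and integrable with respect to $d(m^2)$. The integral of the error over $m\le m_0$ is $O(N^{-1-\ga})$, with $\ga=\ga_1/4$. The Bessel term is negligible for $m\ge m_0$. Since $\int_0^\infty yK_0(y)\,dy=1$,
\[
\frac12\int_0^\infty\frac L{\pi v}\sum_{k\ge1}K_0\Big(\frac{2mkL}v\Big)\,d(m^2)=\frac v{4\pi L}\sum_{k\ge1}\frac1{k^2}=\frac{\pi v}{24L}.
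\]

These estimates are uniform in $\beta$. Letting $\beta\to\infty$ in (\ref{H5}), we find numbers $A_N,B_N$ such that
\[
E(L)=A_NL+B_N-\frac{\pi v}{24L}+O(N^{-1-\ga}),\qquad N\le L\le4N.
\]
Comparing the formulas for $N$ and $2N$ at $L=2N$ and $L=4N$ gives $|A_N-A_{2N}|\le CN^{-2-\ga}$ and $|B_N-B_{2N}|\le CN^{-1-\ga}$. Thus $A_N$ and $B_N$ converge at these rates as $N\to\infty$ through powers of $2$. This proves (\ref{D1}).
\end{proof}

\end{document}
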